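\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Normality and the Uniform Symbolic Topology Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a normal domain of prime characteristic, either $F$-finite or essentially of finite type over an excellent local ring. Polstra proved that a single constant $C$ satisfies $I^{(Cn)}\subseteq I^n$ for all ideals $I$ and all $n$, provided that some finite extension of $R$ is strongly $F$-regular away from its closed points. We give a short proof that makes no use of the finite extension, so the conclusion holds for every such $R$. The proof is a dimension count in a completed local ring of the product $R^{\NN}$. The same argument gives Polstra's uniform comparison of splitting ideals with Frobenius powers in strongly $F$-regular rings.
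\end{abstract}
\maketitle

\section{Introduction}

Let $I$ be an ideal of a commutative Noetherian domain $R$. The $n$th \emph{symbolic power} $I^{(n)}$ consists of those $x\in R$ such that $wx\in I^n$ for some nonzerodivisor $w$ on $R/I$. Hartshorne asked when the symbolic and ordinary powers of a prime define the same topology, \cite{Har70}. Swanson showed that when they do, the comparison is linear, with a slope that may depend on the ideal, \cite{Swa00}. A ring $R$ of finite dimension has the \emph{Uniform Symbolic Topology Property} if one slope serves all ideals: there is a constant $C$ such that $I^{(Cn)}\subseteq I^n$ for all $I\subseteq R$ and all $n\in\NN=\{1,2,\ldots\}$.

Regular rings of finite dimension have this property by work of Ein, Lazarsfeld, and Smith, Hochster and Huneke, Ma and Schwede, and Murayama, \cite{ELS01,HH02,MS18,Mur23}. For singular rings in characteristic $p>0$, the results closest to ours are the following.
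\begin{itemize}
\item Huneke, Katz, and Validashti treat $F$-finite isolated singularities, \cite{HKV09}, and descent along finite extensions for prime ideals, \cite{HKV15}.
\item Huneke and Katz treat prime ideals in abelian extensions of regular rings, \cite{HK19}.
\item Polstra proves Theorem~\ref{thm Polstra} below, \cite[Main Theorem~1]{Pol24}.
\item Luo and Polstra give a second proof, with an explicit constant, for local $F$-finite strongly $F$-regular rings, \cite[Section~4]{LP26}. They bound valuations of splitting ideals from below by means of the $F$-signature. That bound is vacuous at a point that is not strongly $F$-regular, where the $F$-signature is zero.
\end{itemize}

\begin{theorem}[Polstra]\label{thm Polstra}
Suppose that a normal domain $R$ of characteristic $p>0$ is $F$-finite or essentially of finite type over an excellent local ring, and has a finite extension $S$ that is strongly $F$-regular at each non-maximal prime. Then $R$ has the Uniform Symbolic Topology Property.
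\end{theorem}

\subsection*{Summary of Main Results}
Our aim is a simple proof of Theorem~\ref{thm Polstra}. The proof never refers to $S$, so it establishes the following stronger statement.

\begin{maintheorem}\label{main USTP}
Let $R$ be a normal domain of characteristic $p>0$. If $R$ is $F$-finite, or essentially of finite type over an excellent local ring, then $R$ has the Uniform Symbolic Topology Property.
\end{maintheorem}

This generality is left open in \cite[Section~3]{Pol24}. It includes a positive answer to \cite[Question~1.1]{HKV15} for normal complete local domains of prime characteristic. The method also recovers \cite[Main Theorem~2]{Pol24}, which concerns the \emph{splitting ideals}
\[
I_e(\fb)=\{x\in R\mid \varphi(F^e_*x)\in\fb \text{ for all }\varphi\in\Hom_R(F^e_*R,R)\}.
\]

\begin{maintheorem}[Polstra]\label{main splitting}
For every $F$-finite strongly $F$-regular domain $R$ there is an integer $e_0$ such that $I_{e+e_0}(I)\subseteq I^{[p^e]}$ whenever $I\subseteq R$ is an ideal and $e\geq 0$.
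\end{maintheorem}

Here is the idea. If Main Theorem~\ref{main USTP} fails for an $F$-finite ring $R$, then the failure is witnessed by a sequence of ideals $\fa_i$ and valuations $\nu_i$. The valuations determine a prime of the product ring $R^{\NN}$, and the completion $T$ at that prime is a Noetherian normal domain (Lemma~\ref{lem T}). Any sequence of elements $y_i\in\fa_i^{(i)}$ defines an element $y\in T$ with $\dim T/yT=\dim T$, so $y=0$ (Proposition~\ref{prop vanishing}). But the Uniform Artin--Rees Theorem shows that some such sequence is nonzero in $T$ (Proposition~\ref{prop nonvanishing}).

\begin{remark}
These three steps replace the induction along chains of primes in the singular locus in \cite[Section~4]{Pol24} and the Galois descent in \cite[Section~5]{Pol24}. We do not use Swanson's theorem, the Uniform Chevalley Theorem of \cite{HKV09}, the Izumi--Rees theorem, or the $F$-signature. We share with \cite{Pol24} the use of Huneke's uniform theorems and of the gamma construction. The main additional input is the Radu--Andr\'e theorem. Unlike those of \cite{LP26}, our constants are not effective.
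\end{remark}

\begin{remark}
Several ingredients are borrowed. Lemma~\ref{lem splitting}, which we prove in full, is a form of the Frobenius and Artin--Rees technique of \cite{HH02,HKV09}. The same technique appears in the bootstrapping theorem \cite[Theorem~3.5]{HK19} and in \cite[Main Theorem~3]{Pol24}. Valuations of splitting ideals are used to control symbolic powers in \cite{LP26}. The ring $T$ is a variant of Schoutens' catapower of a local ring, \cite{Sch13}, and the normality of catapowers of $F$-finite normal local rings is recorded by Sato, \cite[Section~2]{Sat19}. Proposition~\ref{prop vanishing} uses semicontinuity of the number of generators of a Frobenius pushforward, which goes back to Kunz, \cite{Kun76}, and it plays the role that the Uniform Chevalley Theorem plays in \cite{HKV09}. The new step is to run this argument at the prime of $R^{\NN}$ defined by a sequence of valuations.
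\end{remark}

\subsection*{Paper Organization}
Section~\ref{sec prelim} states the results we quote and proves one lemma on splitting ideals. Section~\ref{sec sequences} carries out the three steps above. Section~\ref{sec main} deduces the main theorems.

\section{Preliminary Results}\label{sec prelim}

\subsection{Rings of Prime Characteristic}
All rings have prime characteristic $p$, and $q$ stands for $p^e$. We write $F^e_*R$ for $R$ with the module structure $a\cdot F^e_*x=F^e_*(a^qx)$, and $J^{[q]}$ for the ideal generated by the $q$th powers of the elements of $J$. A ring $R$ is \emph{$F$-finite} if it is Noetherian and $F_*R$ is finitely generated. An $F$-finite domain is \emph{strongly $F$-regular} if for each $x\neq0$ some $R$-linear map $F^e_*R\to R$, with $e\geq1$, sends $F^e_*x$ to $1$. For an $R$-algebra $T$, the \emph{relative Frobenius} maps are
\[
T\otimes_RF^e_*R\longrightarrow F^e_*T,\qquad t\otimes F^e_*x\longmapsto F^e_*(t^qx).
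\]
We write $T\otimes_RF^e_*R=F^e_*T$ when this map is an isomorphism. A ring map is \emph{regular} if it is flat with geometrically regular fibers.

\begin{theorem}[Standard facts]\label{thm facts}\leavevmode
\begin{enumerate}
\item\label{fact RA} A map of Noetherian rings $R\to T$ is regular if and only if $T\otimes_RF_*R\to F_*T$ is flat, \cite{Rad92,And93}.
\item\label{fact normal} If $R\to T$ is a regular map of Noetherian rings and $R$ is normal, then $T$ is normal, \cite[Corollary to Theorem~23.9]{Mat89}.
\item\label{fact completion} Let $(D,\fn)$ be a local ring, not necessarily Noetherian, with $\fn/\fn^2$ finite dimensional. Then $T=\varprojlim D/\fn^n$ is a complete Noetherian local ring, and its maximal ideal $\fm$ satisfies $T/\fm^n=D/\fn^n$ for all $n$, \cite[Chapter~0, 7.2.7 and 7.2.8]{EGA}.
\item\label{fact gamma} A normal ring essentially of finite type over a complete Noetherian local ring has a faithfully flat extension that is normal and $F$-finite. This is the gamma construction of Hochster and Huneke, see \cite[Lemma~3.2 and Theorem~3.4]{Mur21}.
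\item\label{fact SFR} Let $T$ be an $F$-finite domain and $c\neq0$ an element such that $F_*T_c$ is free over $T_c$, so that $T_c$ is regular, \cite{Kun69}. If some $T$-linear map $F^e_*T\to T$, with $e\geq 1$, sends $F^e_*c$ to $1$, then $T$ is strongly $F$-regular, \cite[Theorem~3.3]{HH89}.
\end{enumerate}
\end{theorem}

Item (\ref{fact SFR}) is needed only for Main Theorem~\ref{main splitting}.

\subsection{Uniform Properties of Noetherian Rings}
By a \emph{valuation} of a Noetherian domain $R$ we mean a real valuation $\nu$ of its fraction field that is nonnegative on $R$. We set $\nu(0)=\infty$ and $\nu(J)=\min_{x\in J}\nu(x)$. An element $x$ lies in the integral closure $\overline{J}$ if and only if $\nu(x)\geq\nu(J)$ for every valuation $\nu$, \cite[Section~6.8]{SH06}.

\begin{theorem}[{Uniform Artin--Rees and Brian\c{c}on--Skoda, \cite[Theorems~4.12 and~4.13]{Hun92}}]\label{thm Huneke}
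Let $R$ be an $F$-finite domain and $c\in R$. There is an integer $k\geq0$ such that
\[
J^{n+k}\cap cR\subseteq cJ^n\qquad\text{and}\qquad\overline{J^{n+k}}\subseteq J^n
\]
for all ideals $J\subseteq R$ and all $n\in\NN$.
\end{theorem}

\subsection{Splitting Ideals}

\begin{lemma}\label{lem splitting}
Let $R$ be an $F$-finite domain. There is $h\in\NN$ such that the following hold for all ideals $J,\fb\subseteq R$, all $s\in R$, all $n\in\NN$, and all $e\geq0$.
\begin{enumerate}
\item\label{split BS} $\overline{J^h}\subseteq J$ and $J^{hq}\subseteq J^{[q]}$.
\item\label{split symbolic} $J^{(hnq)}\subseteq I_e(J^{(n)})$.
\item\label{split AR} If $s\fb\subseteq J^h$, then $s^qI_e(\fb)\subseteq J^q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $F^e_*R$ with $R^{1/q}$. Choose a free $R$-submodule $G\subseteq R^{1/p}$ and $0\neq a\in R$ with $aR^{1/p}\subseteq G$, and put $c=a^2$. We claim that for every $e$ there is a free $R$-module $G_e$ with
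\[
cR^{1/q}\subseteq G_e\subseteq R^{1/q}.
\]
Take $G_0=R$. If $G_e=\bigoplus_jRu_j$, then $aR^{1/pq}\subseteq c^{1/p}R^{1/pq}\subseteq\bigoplus_jR^{1/p}u_j^{1/p}$, so we may take $G_{e+1}=\bigoplus_jGu_j^{1/p}$. Now let $k$ be given by Theorem~\ref{thm Huneke} for this $c$, and set $h=k+1$.

(\ref{split BS}) The first containment holds by the choice of $k$. Since $J^q$ and $J^{[q]}$ have the same value under every valuation, it follows that $J^{hq}\subseteq\overline{(J^{[q]})^h}\subseteq J^{[q]}$.

(\ref{split symbolic}) Suppose that $wx\in J^{hnq}$, where $w$ is a nonzerodivisor on $R/J$. Then $w^qx\in(J^n)^{[q]}$ by (\ref{split BS}). Hence $w\varphi(F^e_*x)\in J^n$ for every $\varphi\in\Hom_R(F^e_*R,R)$.

(\ref{split AR}) Let $x\in I_e(\fb)$. The coordinates of $cx^{1/q}$ in a basis of $G_e$ are $R$-linear functions of $x^{1/q}$, so they lie in $\fb$. Thus $c^qx\in\fb^{[q]}$, and $c^qs^qx\in J^{hq}=J^{q+kq}$. Theorem~\ref{thm Huneke} gives $(J^{n+k}:c)\subseteq J^n$ for all $n$. Applying this $q$ times yields $s^qx\in J^q$.
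\end{proof}

\section{On Sequences of Ideals and Valuations}\label{sec sequences}

In this section $R$ is an $F$-finite normal domain, $h$ is the constant of Lemma~\ref{lem splitting}, and $\nu_1,\nu_2,\ldots$ are valuations of $R$. Fix a nonprincipal ultrafilter $\UU$ on $\NN$. The phrase \emph{almost all $i$} means all $i$ in some member of $\UU$, and $\lim_{\UU}$ is the limit along $\UU$ in $[0,\infty]$.

Let $B=R^{\NN}$ be the $R$-algebra of all sequences $b=(b_i)$ in $R$. For ideals $\fb_i\subseteq R$, the notation $\prod_i\fb_i\subseteq B$ means their Cartesian product. Put
\[
\fP=\{b\in B\mid \textstyle\lim_{\UU}\nu_i(b_i)>0\}.
\]
The function $b\mapsto\lim_{\UU}\nu_i(b_i)$ is nonnegative, vanishes at $1$, takes products to sums, and satisfies the ultrametric inequality. So $\fP$ is a prime ideal. Let $(D,\fn,L)$ be the local ring $B_{\fP}$, and let $T=\varprojlim D/\fn^n$. The rings $B$ and $D$ need not be Noetherian.

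\begin{lemma}\label{lem T}
The ring $T$ is a complete Noetherian local domain, flat over $R$. If $\fm$ is its maximal ideal, then for all $e$,
\[
B\otimes_RF^e_*R=F^e_*B,\qquad T\otimes_RF^e_*R=F^e_*T,\qquad T/\fm^{[q]}=D/\fn^{[q]}.
\]
\end{lemma}

\begin{proof}
Tensoring with the finitely presented module $F^e_*R$ commutes with direct products. This gives the first equality, and localizing gives $D\otimes_RF^e_*R=F^e_*D$. Hence $F^e_*(D/\fn^{[q]})=L\otimes_RF^e_*R$ is finite dimensional over $L$, and $D/\fn^{[q]}$ has finite length. As $\fn^{[q]}\subseteq\fn^q$, it follows that $\fn/\fn^2$ is finite dimensional and that the ideals $\fn^{[q]}$ define the $\fn$-adic topology. By Theorem~\ref{thm facts}~(\ref{fact completion}), $T$ is a complete Noetherian local ring and $T/\fm^{[q]}=D/\fn^{[q]}$.

The $T$-module $T\otimes_RF^e_*R$ is finitely generated, hence complete. With $q'$ running over the powers of $p$, we obtain
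\[
T\otimes_RF^e_*R=\varprojlim_{q'}\big((D/\fn^{[q']})\otimes_RF^e_*R\big)=\varprojlim_{q'}F^e_*(D/\fn^{[qq']})=F^e_*T.
\]
By Theorem~\ref{thm facts}~(\ref{fact RA}) and~(\ref{fact normal}), the map $R\to T$ is regular and $T$ is normal. A normal local ring is a domain.
\end{proof}

This lemma is the only place where the $F$-finite case uses normality.

\begin{proposition}\label{prop vanishing}
Let $\fa_i\subseteq R$ be ideals with $\nu_i(\fa_i)=1$. Then every $y\in\prod_i\fa_i^{(i)}$ maps to zero in $T$.
\end{proposition}

\begin{proof}
Fix $e$, and let $r$ be the rank of $F^e_*R$. Choose $m$ generators of $F^e_*R$ and a finite matrix $\Lambda$ whose columns generate their relations. Thus $\Lambda$ has $m$ rows and rank $m-r$. Let $Y_i$ be an $m\times m$ matrix over $R$ expressing multiplication by $F^e_*y_i$ in these generators. Then $M_i=(\Lambda\mid Y_i)$ presents $F^e_*(R/y_iR)$, and the matrix $M=(M_i)_i$ over $B$ presents $F^e_*(B/yB)$.

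Let $i\geq hq$. By Lemma~\ref{lem splitting}~(\ref{split BS}) there is a nonzerodivisor $w$ on $R/\fa_i$ with $w^qy_i\in\fa_i^{[q]}$, that is, $wF^e_*y_i\in\fa_iF^e_*R$. Modulo $\fa_i$, the columns of $wM_i$ are therefore combinations of the columns of $\Lambda$. The minors of $\Lambda$ of size $m-r+1$ vanish, so those of $wM_i$ lie in $\fa_i$. Cancelling a power of $w$, so do those of $M_i$.

Since $\nu_i(\fa_i)=1$, the minors of $M$ of size $m-r+1$ lie in $\fP$. So $M$ has rank at most $m-r$ over $L$. Writing $\ell$ for length, we get
\[
r\leq\dim_L\big(L\otimes_BF^e_*(B/yB)\big)=[L:L^q]\cdot\ell\big(T/(yT+\fm^{[q]})\big).
\]
By Lemma~\ref{lem T}, $r$ is also the rank of $F^e_*T$ over $T$. That rank is $[L:L^q]\,q^{d}$ with $d=\dim T$, because $T$ is a finite extension of $L[[t_1,\ldots,t_d]]$ and the degree $[E:E^q]$ of a field $E$ is unchanged by finite extension. Therefore
\[
\ell\big(T/(yT+\fm^{[q]})\big)\geq q^{d}\qquad\text{for all }q.
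\]
If $\fm$ is generated by $g\geq1$ elements, then $\fm^{gq}\subseteq\fm^{[q]}$, so the left side is $O(q^{\dim T/yT})$. Hence $\dim T/yT=\dim T$. As $T$ is a domain, $y=0$ in $T$.
\end{proof}

\begin{proposition}\label{prop nonvanishing}
Let $\fb_i\subseteq R$ be ideals and $e_i\geq0$ integers with $\nu_i(I_{e_i}(\fb_i))<p^{e_i}/i$ for all $i$. Then some $y\in\prod_i\fb_i$ has nonzero image in $T$.
\end{proposition}

\begin{proof}
Suppose not, and fix $q=p^e\geq h$. The module $N=F^e_*(B/\fP^{[q]})=(B/\fP)\otimes_RF^e_*R$ is finitely generated over the domain $B/\fP$. So some $t\in B\setminus\fP$ multiplies $N$ into a free submodule, and hence kills the torsion of $N$. Each $y\in\prod_i\fb_i$ vanishes in $T/\fm^{[q]}=D/\fn^{[q]}$, so its class in $N$ is torsion. With $s=t^q$, this gives
\begin{equation}\label{eq s}
sy\in\fP^{[q]}\subseteq\fP^h\qquad\text{for all }y\in\textstyle\prod_i\fb_i.
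\end{equation}
As $s\notin\fP$, we have $\lim_{\UU}\nu_i(s_i)=0$. In particular $s_i\neq0$ for almost all $i$. For these $i$, put
\[
J_i=\{x\in R\mid\nu_i(x)\geq\nu_i(s_i)+1/i\}.
\]
If $s_i\fb_i\subseteq J_i^h$, then Lemma~\ref{lem splitting}~(\ref{split AR}) gives $s_i^{p^{e_i}}I_{e_i}(\fb_i)\subseteq J_i^{p^{e_i}}$. Applying $\nu_i$ gives $\nu_i(I_{e_i}(\fb_i))\geq p^{e_i}/i$, contrary to the hypothesis. So we can choose $y_i\in\fb_i$ with $s_iy_i\notin J_i^h$. For the remaining $i$, put $y_i=0$.

By \eqref{eq s}, $sy$ is a finite sum of products of $h$ elements of $\fP$. Each of the finitely many factors $b$ that occur satisfies
\[
\textstyle\lim_{\UU}\nu_i(b_i)>0=\lim_{\UU}(\nu_i(s_i)+1/i),
\]
so $b_i\in J_i$ for almost all $i$. Hence $s_iy_i\in J_i^h$ for almost all $i$, a contradiction.
\end{proof}

\section{Uniform Linear Equivalence of Topologies}\label{sec main}

\subsection{Proof of Main Theorem~\ref{main USTP}}
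First let $R$ be $F$-finite, and take $h$ from Lemma~\ref{lem splitting}. We claim that there is $C\in\NN$ such that
\begin{equation}\label{eq valuative}
\nu(I^{(n)})\geq\frac{n}{C}\,\nu(I)\qquad\text{for all ideals }I,\text{ all valuations }\nu,\text{ and all }n\in\NN.
\end{equation}
This suffices, since it gives $I^{(Chn)}\subseteq\overline{I^{hn}}\subseteq I^n$ by Lemma~\ref{lem splitting}~(\ref{split BS}).

Suppose that the claim is false. Then for each $i$, inequality \eqref{eq valuative} fails with $C=2hi^2$ for some ideal $\fa_i$, valuation $\nu_i$, and integer $n_i$. Necessarily $0<\nu_i(\fa_i)<\infty$, and we rescale so that $\nu_i(\fa_i)=1$. There is then $x_i\in\fa_i^{(n_i)}$ with $\nu_i(x_i)<n_i/(2hi^2)$. Choose $q_i=p^{e_i}\geq n_i$, and let $k_i=\lceil hiq_i/n_i\rceil\leq2hiq_i/n_i$. By Lemma~\ref{lem splitting}~(\ref{split symbolic}),
\[
x_i^{k_i}\in\fa_i^{(hiq_i)}\subseteq I_{e_i}\big(\fa_i^{(i)}\big),\qquad\text{while}\qquad\nu_i(x_i^{k_i})<q_i/i.
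\]
By Proposition~\ref{prop nonvanishing}, some element of $\prod_i\fa_i^{(i)}$ is nonzero in $T$. This contradicts Proposition~\ref{prop vanishing}.

Now let $R$ be essentially of finite type over an excellent local ring $A$. Replacing $A$ by $A/pA$, we may assume that $A$ has characteristic $p$. The map $R\to R\otimes_A\widehat{A}$ is faithfully flat and regular, so its target is normal. By Theorem~\ref{thm facts}~(\ref{fact gamma}), $R$ has a faithfully flat extension $R_1\times\cdots\times R_l$ in which each $R_j$ is an $F$-finite normal domain. Let $C$ be a constant for the Uniform Symbolic Topology Property that works in every $R_j$. By flatness, a nonzerodivisor on $R/I$ remains one on $R_j/IR_j$. Therefore $I^{(Cn)}R_j\subseteq(IR_j)^{(Cn)}\subseteq I^nR_j$ for every $j$, and faithful flatness gives $I^{(Cn)}\subseteq I^n$. This proves Main Theorem~\ref{main USTP}, and with it Theorem~\ref{thm Polstra}.\qed

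\begin{remark}
Normality cannot simply be dropped, even at one closed point. Let $S=\mathbb{F}_p[u,v]$ and $R=\{f\in S\mid f(0,0)=f(0,1)\}$, and consider the prime $\fp=vS\cap R=v(u,v-1)S$. For every $n$ we have $uv^n\in\fp^{(n)}$, because $u^{n-1}\cdot uv^n=(uv)^n$ and $u\in R\setminus\fp$. But $uv^n\notin\fp^2$, because $\fp^2\subseteq(u,v-1)^2S$. So the variant of Theorem~\ref{thm Polstra} in \cite[Section~5.2]{Pol24}, which allows isolated non-normal points, needs a further hypothesis.
\end{remark}

\subsection{Proof of Main Theorem~\ref{main splitting}}
Strongly $F$-regular rings are normal, \cite{HH89}, so Section~\ref{sec sequences} applies. Composing maps shows that $I_{e+j}(I)\subseteq I_e(I_j(I))$. Also $I_j(I)\subseteq I$: the map $R\to F^j_*R$ has a splitting $\pi$, and $\pi(F^j_*(x^{p^j-1}\cdot x))=x$. It follows that $I_i(I)\subseteq I_e(I)$ for $i\geq e$.

It suffices to find $i\in\NN$ such that
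\[
\nu(I_{e+i}(I))\geq\frac{p^e}{i}\,\nu(I)\qquad\text{for all ideals }I,\text{ all valuations }\nu,\text{ and all }e\geq0.
\]
Indeed, if $p^j\geq hi$, this gives $I_{e+j+i}(I)\subseteq\overline{(I^{[q]})^h}\subseteq I^{[q]}$.

If there is no such $i$, then after rescaling we obtain $\fa_i$, $\nu_i$, and $e_i$ with $\nu_i(\fa_i)=1$ and
\[
\nu_i\big(I_{e_i}(I_i(\fa_i))\big)\leq\nu_i\big(I_{e_i+i}(\fa_i)\big)<p^{e_i}/i.
\]
By Proposition~\ref{prop nonvanishing}, some $y\in\prod_iI_i(\fa_i)$ is nonzero in $T$.

Choose $0\neq c\in R$ with $F_*R_c$ free over $R_c$, and a map $F^e_*R\to R$, with $e\geq1$, sending $F^e_*c$ to $1$. Both properties pass to $T$ by Lemma~\ref{lem T}, so $T$ is strongly $F$-regular by Theorem~\ref{thm facts}~(\ref{fact SFR}). Thus, for some possibly different $e$, there is $\psi\in\Hom_T(F^e_*T,T)$ with $\psi(F^e_*y)=1$.

By flat base change, $\psi$ is a $T$-linear combination of maps $1\otimes\varphi$ with $\varphi\in\Hom_R(F^e_*R,R)$. The value of $1\otimes\varphi$ on $F^e_*y$ is the image in $T$ of the sequence $(\varphi(F^e_*y_i))_i$. This sequence lies in $\fP$, since $y_i\in I_e(\fa_i)$ for all $i\geq e$. Hence $\psi(F^e_*y)\in\fm$, a contradiction.\qed

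\end{document}
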